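\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{conjecture}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\calm}{\operatorname{calm}}
\newcommand{\vac}{\operatorname{vac}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}

\begin{document}
\title{Collapse of the interacting self-avoiding walk on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interacting self-avoiding walk on $\Z^2$, where a walk with $m$ vertices receives a factor $e^\beta$ for each pair of non-consecutive neighbouring vertices. It has long been conjectured that for large $\beta$ the walk collapses into a compact globule. We prove this conjecture. For $\beta$ large, the diameter and the outer perimeter are of order $\sqrt m$, with exponential tails, both for walks and for polygons. The free energy of walks exists and equals that of polygons, and the logarithm of the polygon partition function has a negative correction of exact order $\sqrt m$. We also show that a polygon confined in a large box has a first-order transition in the monomer fugacity, where the density jumps from $0$ to nearly $1$. The proof is a discrimination by specific entropy and needs no description of the dense phase.
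\end{abstract}

\section{Introduction}

In this paper we consider the interacting self-avoiding walk (ISAW) on the square lattice. A self-avoiding walk is weighted by $e^{\beta I}$, where $I$ counts the pairs of vertices which are neighbours in the lattice but are not consecutive along the walk. Self-avoidance tends to swell the walk, while the attraction tends to fold it.

The model goes back to Orr \cite{Orr} and is the standard lattice description of a polymer in a poor solvent. The physics literature predicts that, beyond a value of $\beta$ called the theta point, a walk with $m$ vertices is \emph{collapsed}: it forms a globule of diameter of order $\sqrt m$. We refer to \cite{DS} and \cite[Chapter 6]{dH}. Owczarek, Prellberg and Brak \cite{OPB} conjectured that the partition function then contains a surface factor $e^{-\sigma\sqrt m}$.

Rigorous results on collapse concern walks with a built-in direction. The partially directed walk is understood in great detail \cite{BGW,CNP}, and P\'etr\'elis and Torri \cite{PT} proved a collapse transition for prudent walks. In these models the collapsed phase has no bulk entropy and its free energy is explicit. Condensation is also known for a simple random walk penalised by the boundary of its range \cite{BY}, where there is no self-avoidance. For undirected self-avoiding walks, Tesi, Janse van Rensburg, Orlandini and Whittington \cite{TROW} obtained the free energy of polygons for all $\beta$, and that of walks for $\beta\le0$. The results of \cite{Ue,HH,BSW} deal with a weak attraction in variants of the model. To our knowledge, the existence of a collapsed phase for the ISAW was open in every dimension $d\ge2$, as was the existence of its free energy for large $\beta$.

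We prove both statements on $\Z^2$. The attraction acts as a penalty on the boundary of the set of visited sites, so it is easy to see that the walk is locally dense when $\beta$ is large. The difficulty is global. A dense polymer has positive entropy, it is believed to be critical \cite{JK}, and its entropy per site depends on the shape of the boundary. An error $\varepsilon m$ on this entropy, however small $\varepsilon$ is, hides the surface term $\beta\sqrt m$. No cluster expansion and no reflection positivity is available for the dense phase.

Our main tool is taken from the work of Dereudre and Houdebert \cite{DH} on the Widom--Rowlinson model with random radii. They make a finite volume measure stationary, control its specific entropy, and conclude that it beats every measure in a degenerate class, namely the monochromatic ones. We use this \emph{discrimination by specific entropy} locally. The degenerate configurations are now those with large empty or frozen regions. We fill these regions with an independent sample of an optimal stationary measure. The entropy of such a sample in a set of any shape is at least the volume times the specific entropy, so the unknown bulk free energy cancels exactly.

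What remains is the price of sewing the sample to the polymer. As $\Z^2$ is bipartite, a dense polymer carries a conserved flux \cite{JK}, and a mismatch of flux can only be absorbed by vacant sites. In the worst case these cost exactly as much as the boundary that was erased. We show that this case forces the polymer to be frozen on a large area, and the entropy recovered there pays for the sewing. The general scheme, in which one first finds a stable phase and then uses it to bound contours, is that of Pirogov--Sinai theory in the form given by Zahradn\'ik \cite{Za}. Merging polygons by flipping a plaquette is a classical device, see \cite{MS,DKY}.

Section \ref{sec:prel} contains the definitions and tools, and Section \ref{sec:results} the results. Theorems \ref{th:dense} and \ref{th:collapse} are deduced from a filling estimate in Sections \ref{sec:dense} and \ref{sec:collapse}. This estimate is proved in Section \ref{sec:filling}, and two combinatorial lemmas are proved in Section \ref{sec:lemmas}.

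\section{Preliminaries}\label{sec:prel}

\subsection{Space}

Let $\Lambda_N=\{1,\dots,N\}^2$. For $U\subset\Z^2$, let $\partial U$ be the set of edges with exactly one endpoint in $U$. We call $|\partial U|$ the perimeter of $U$, and we write $U^{(r)}=U+([-r,r]^2\cap\Z^2)$. The words \emph{adjacent} and \emph{connected} refer to nearest neighbours, and \emph{$*$-connected} refers to $\ell^\infty$ distance one. When speaking of lines and curves we identify a site with the closed unit square centred at it.

We use the following standard facts. If $U$ is finite and both $U$ and its complement are connected, then $\partial U$ is dual to a simple cycle, and the sites on either side of this cycle form a $*$-connected set. There are at most $3^s$ such sets of perimeter $s$ up to translation, and each has at most $s^2$ sites. There are at most $C^s$ $*$-connected sets of $s$ sites containing the origin. Here and below $C$ and $c$ denote positive absolute constants which may change from line to line.

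\begin{lemma}\label{lem:dil}
Let $U$ be finite or cofinite, with at most $J$ connected components, and let $e$ be a unit vector. Then $U'=U\cup(U+e)$ has at most $J$ components, $|\partial U'|\le|\partial U|+2J$ and $|U'\setminus U|\le|\partial U|$. In particular
\[
|\partial U^{(r)}|\le|\partial U|+8rJ,\qquad |U^{(r)}\setminus U|\le 4r(|\partial U|+8rJ).
\]
\end{lemma}

\begin{proof}
Let $U$ be finite and let $e$ point to the right. Split the rows of $U$ into maximal intervals. Let $A_1\le|\partial U|$ be the number of intervals, and $A_2$ the number of pairs of intervals in consecutive rows which share a column. Then $A_1-A_2\le J$. In passing to $U'$, the number of horizontal boundary edges does not increase. The number of sites increases by $A_1$, and the number of vertical edges inside the set increases by at least $A_2$. So the number of vertical boundary edges increases by at most $2(A_1-A_2)$. For cofinite $U$, apply this to the intersection with a large box.
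\end{proof}

\subsection{Interacting walks and polygons}

A \emph{configuration} $\omega$ is a subgraph of $\Z^2$ with degrees at most $2$. Its vertices are the \emph{occupied} sites and the other sites are \emph{vacant}. The \emph{state} of a site says whether it is occupied and which of its edges belong to $\omega$, so there are at most $17$ states. We write $|\omega|$ for the number of occupied sites and $\partial\omega$ for the boundary of their set. A \emph{void} is a connected component of the vacant set. A finite $\omega$ has one infinite void $V(\omega)$, and its \emph{outer perimeter} is $\per(\omega)=|\partial V(\omega)|$.

A \emph{walk} is a self-avoiding path started at the origin, and a \emph{polygon} is a simple cycle. Let $I(\omega)$ be the number of lattice edges which join two occupied sites and are not in $\omega$. Define
\[
Z_m=\sum_{\text{walks},\ |\omega|=m}e^{\beta I(\omega)},\qquad
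Z^\circ_m=\sum_{\text{polygons},\ |\omega|=m}e^{\beta I(\omega)},
\]
where polygons are counted up to translation and $m\ge4$ is even in the second sum. The associated probability measures are denoted by $\mathbb P_m$ and $\mathbb P_m^\circ$.

Counting the edges at occupied sites gives $I=m-|\partial\omega|/2$ for polygons, and $I=m+1-|\partial\omega|/2$ for walks. We therefore set $b=\beta/2\ge1$ and, for $x>0$,
\[
\Phi_x(\omega)=x^{|\omega|}e^{-b|\partial\omega|},\qquad
\Xi_N(x)=\sum_{\text{polygons }\omega\subset\Lambda_N}\Phi_x(\omega).
\]
Thus $\Xi_N(x)$ is the partition function of a confined polygon with monomer fugacity $xe^{-\beta}$.

\subsection{Specific entropy}

A \emph{pattern} on $U\subset\Z^2$ declares each site of $U$ either vacant or occupied with exactly two of its four edges. These choices must agree on the edges inside $U$ and create no cycle inside $U$. Edges leaving $U$ are allowed. The weight $\Phi_x(\xi)$ of a pattern is defined as above, where $\partial\xi$ only contains edges with both endpoints in $U$. Let $Y_M(x)$ be the total weight of the patterns on $\Lambda_M$.

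Let $\mathcal P$ be the compact set of translation invariant probability measures on the patterns on $\Z^2$. For $P\in\mathcal P$, let $\rho(P)$ be the density of occupied sites and $e(P)$ the mean number of boundary edges per site. With $H$ the Shannon entropy, the \emph{specific entropy} is $s(P)=\lim M^{-2}H(\xi_{\Lambda_M})$. It is affine and upper semi-continuous \cite[Chapter 15]{Ge}. It is also the conditional entropy of one site given its lexicographic past, so the chain rule gives $H(\xi_U)\ge|U|s(P)$ for every finite $U$. Setting
\[
F_x(P)=s(P)+\rho(P)\log x-b\,e(P),
\]
we obtain, for every finite $U$,
\begin{equation}\label{eq:entropy}
H(\xi_U)+\E\log\Phi_x(\xi_U)\ge|U|F_x(P).
\end{equation}
The \emph{pressure} is $p(x)=\max_{\mathcal P}F_x$, and the maximisers are the \emph{equilibrium measures}. The function $p$ is non-decreasing and convex in $\log x$, and the density of an equilibrium measure is a subgradient. The empty configuration shows that $p\ge0$. We shall often use Gibbs' inequality: a random element $G$ of a finite set with positive weights $\Phi$ satisfies $H(G)+\E\log\Phi(G)\le\log\sum\Phi$.

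A pattern is \emph{full} if it has no vacant site. By submultiplicativity, the number of full patterns on $\Lambda_M$ is $e^{(h+o(1))M^2}$ for some $h$. We have $h>0$. Indeed a path can fill a strip of three rows by choosing repeatedly between crossing one column vertically and covering two columns with an S shape.

\subsection{Local surgery}\label{sec:surgery}

Let $Q$ be a rectangle of sites and let a subset of $\partial Q$ be given, whose elements are called \emph{entries}. A \emph{filling} is a set of edges inside $Q$ which, together with the entries, gives every site of $Q$ degree $0$ or $2$. Its connected components, entries included, are its \emph{pieces}. A \emph{switch} is a plaquette of $Q$ containing exactly two edges of the filling, opposite to each other. A family of pieces is \emph{linked} if some pairwise edge-disjoint switches join them into a connected graph.

\begin{lemma}\label{lem:square}
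Let $Q$ be a square of side $w\ge20$ with an even number of entries. For each corner site with exactly one entry, prescribe one of its two edges in $Q$. Call \emph{sealed} a corner with two entries, and a prescribed edge whose other endpoint also has an entry. Then there is a filling containing the prescribed edges whose non-sealed pieces form a non-empty linked family.
\end{lemma}

\begin{lemma}\label{lem:channel}
For each even $L\ge20$ there are a multiple $w$ of $L$ and an integer $i_0\in[4,w-4]$ with the following property. Let $Q$ have $L$ rows and $w$ columns, and an even number of entries. The entries on the left and right sides are arbitrary. On each of the other two sides the set of columns having an entry is $\emptyset$, $\{i_0\}$ or $\{i_0,i_0+1\}$. Let $a_y$ (respectively $a'_y$) be the indicator that row $y$ has no entry on the left (respectively right). Then there is a filling whose pieces are all linked and whose number of vacant sites is at most
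\[
\frac14\sum_{y=1}^{L-1}\big|(a_y-a_{y+1})-(a'_y-a'_{y+1})\big|+C,
\]
where $C$ does not depend on $L$.
\end{lemma}

Both lemmas are proved in Section \ref{sec:lemmas}. A \emph{tile} is either a square as in Lemma \ref{lem:square}, or a \emph{channel}, that is a possibly rotated rectangle as in Lemma \ref{lem:channel}. The pieces of a channel count as non-sealed.

Tiles are used through the following operation, which we call \emph{sewing}. Consider a finite family of tiles, connected through common sides of length $w$, with an even total number of entries on the remaining sides. Choose a spanning tree of the family. Starting from the leaves, put one or two edges across each side in the tree, at the positions $\{i_0\}$ or $\{i_0,i_0+1\}$, so that every tile has an even number of entries. (If there is no channel, take $i_0=10$.) Fill each tile. Suppose that the result, together with the outside configuration, is a finite union of cycles. Go through the switches, and flip each one whose two edges lie at that moment on different cycles. A flip merges two cycles and does not change the occupied sites. At the end, the sites of all the non-sealed pieces of the family lie on one cycle.

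\section{Results}\label{sec:results}

\subsection{Existence of a dense phase at zero pressure}

The first question is whether a dense polymer can coexist with the vacuum. The following theorem shows that it can.

\begin{theorem}\label{th:dense}
We have $N^{-2}\log\Xi_N(x)\to p(x)$ for every $x>0$. For each $\delta>0$ and all $\beta$ large enough, there is $x_*\in[1/49,1]$ such that
\[
p(x)=0\ \text{ for }x\le x_*,\qquad p(x)\ge(1-\delta)\log(x/x_*)\ \text{ for }x\ge x_*.
\]
At $x_*$ there is an equilibrium measure of density at least $1-\delta$.
\end{theorem}

The idea of the proof is the following. We let $x_*$ be the smallest fugacity with an equilibrium measure of density at least $1-\delta$. If $p(x_*)$ were positive, filling the voids with this measure would show that the density is at least $1-\delta/2$ just below $x_*$, which is absurd.

\subsection{Collapse}

We now come to our main result. We set $f=\beta-\log x_*$.

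\begin{theorem}\label{th:collapse}
There are $\beta_0,c,C>0$ such that the following holds for all $\beta\ge\beta_0$.
\begin{enumerate}
\item For all $m\ge1$ in the first line, and all even $m\ge4$ in the second,
\begin{align*}
e^{fm-C\beta\sqrt m}&\le Z_m\le e^{fm+C\beta\sqrt m},\\
e^{fm-C\beta\sqrt m}&\le Z^\circ_m\le e^{fm-c\beta\sqrt m}.
\end{align*}
\item For the same values of $m$ and all $t\ge C\sqrt m$,
\[
\mathbb P_m(\per\ge t)\le e^{-c\beta t},\qquad \mathbb P^\circ_m(\per\ge t)\le e^{-c\beta t}.
\]
\end{enumerate}
\end{theorem}

The $\ell^\infty$ diameter of $\omega$ always lies between $\sqrt m-1$ and $\per(\omega)/2$. So it is of order $\sqrt m$, outside an event of probability $e^{-c\beta\sqrt m}$. For the upper bounds we fill the space around many copies of the polymer with the dense phase, whose pressure is zero. The lower bounds follow from Theorem \ref{th:dense} by concatenation.

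\begin{remark}
We do not prove that the walk is extended for small $\beta$, nor that the free energy has a singularity at the theta point. Our sewing estimate is also specific to dimension two. Finally, for open walks we bound the size of the surface term but we do not determine its sign, because the two endpoints are brought to the surface by a crude surgery. The prediction of \cite{OPB} suggests the following sharper statement, which remains open.
\end{remark}

\begin{conjecture}
For large $\beta$, the sequence $(fm-\log Z_m)/\sqrt m$ has a positive limit.
\end{conjecture}

\section{Proof of Theorem \ref{th:dense}}\label{sec:dense}

\subsection{Construction of a good stationary measure}

\begin{proposition}\label{prop:pressure}
We have $p(x)=\lim M^{-2}\log Y_M(x)=\lim N^{-2}\log\Xi_N(x)$, and $p(x)\ge h+\log x$. Moreover, for $x\ge1/49$ and $N\ge80$,
\begin{equation}\label{eq:closing}
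\Xi_N(x)\ge\exp\big(p(x)(N-60)^2-CbN\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:entropy} and Gibbs' inequality, $Y_M\ge e^{pM^2}$. For the converse we follow \cite{DH}. Let $P_M$ be the law on the patterns on $\Lambda_M$ proportional to $\Phi_x$. Put independent copies of $P_M$ in the boxes of a tiling, and average over translations. The resulting stationary field $\bar P_M$ of site states has specific entropy $M^{-2}H(P_M)$. Hence $F_x(\bar P_M)\ge M^{-2}\log Y_M-Cb/M$. A fixed window lies inside one box with probability tending to one, so every accumulation point of $(\bar P_M)$ belongs to $\mathcal P$. Upper semi-continuity gives the first limit. Keeping only full patterns gives $p\ge h+\log x$.

A polygon which is not contained in a box of the tiling induces a pattern on each box. Thus $\limsup N^{-2}\log\Xi_N\le M^{-2}\log Y_M$ for every $M$. Now let $M$ be the largest multiple of $20$ not exceeding $N-40$. Surround a pattern on a box of side $M$ by a ring of squares of side $20$, and sew them. The number of entries is even, and the prescribed edges can be chosen so that no piece is sealed. We obtain a polygon which extends the pattern and fits in $\Lambda_N$. The weight is multiplied by at least $(x\wedge1)^{CN}e^{-CbN}$. This gives \eqref{eq:closing} and the second limit.
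\end{proof}

A plaquette is \emph{horizontally calm} if its two horizontal edges are both present or both absent. \emph{Vertically calm} plaquettes are defined in the same way. Given $\kappa>0$, a pattern on a box of side $\ell$ is \emph{bad} unless it is empty, or it is full and has at least $\kappa\ell^2$ calm plaquettes of each kind.

\begin{lemma}\label{lem:local}
There is an absolute constant $\kappa\in(0,1/4)$ with the following property. For every $\varepsilon>0$ there is $\ell\ge2$ such that, for $b$ large enough and all $x\le1$,
\begin{equation}\label{eq:local}
\sum_{\xi\text{ on }\Lambda_\ell}\Phi_x(\xi)\exp\Big(\frac b2|\partial\xi|+\frac h3\ell^2\,\mathbf 1_{\xi\text{ is bad}}\Big)\le e^{(p(x)+\varepsilon)\ell^2}.
\end{equation}
For $x=1$ this remains true if the empty pattern is counted as bad.
\end{lemma}

\begin{proof}
A full pattern is determined by the edges leaving the box, the horizontal edges of the bottom row, and the set of horizontally calm plaquettes. Indeed these data give all the horizontal edges, and the degree condition then gives the vertical ones row by row. So there are at most $2^{5\ell+1}\sum_{i<\kappa\ell^2}\binom{\ell^2}{i}$ full bad patterns. This is at most $e^{h\ell^2/2}$ for $\kappa$ small and $\ell$ large. Since $p\ge h+\log x$, they contribute at most $e^{p\ell^2}$. The other full patterns contribute at most $e^{(p+\varepsilon/2)\ell^2}$ for $\ell$ large. The patterns which are neither full nor empty contribute at most $7^{\ell^2}e^{h\ell^2/3-b/2}\le1$. The empty pattern contributes $1$, or $e^{h\ell^2/3}\le e^{p(1)\ell^2}$ in the last assertion.
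\end{proof}

Let $P$ be an equilibrium measure at $x\le1$. By \eqref{eq:entropy}, \eqref{eq:local} and Gibbs' inequality, a box is bad with probability at most $3\varepsilon/h$. We fix $\delta\le1/2$ and take $\varepsilon\le h\delta/3$. A pattern which is not bad has at least $\kappa\ell^2$ calm plaquettes of each kind. So, for each kind,
\begin{equation}\label{eq:calm}
P(\text{a given plaquette is calm})\ge c_1:=\kappa/2.
\end{equation}
For $x=1$ the same argument gives $\rho(P)\ge1-\delta$.

Consider the set of $x\le1$ having an equilibrium measure of density at least $1-\delta$. It contains $1$. Its elements satisfy $0\le p(x)\le\log7+\frac12\log x$, that is $x\ge1/49$. It is closed by compactness and upper semi-continuity. We let $x_*$ be its minimum, and $P_*$ a corresponding equilibrium measure. Unless stated otherwise, we now write $\Phi=\Phi_{x_*}$ and $p=p(x_*)$.

\subsection{The filling estimate}

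\begin{definition}
A finite non-empty configuration $\omega$ is \emph{exposed} if each of its components has a vertex adjacent to $V(\omega)$, and each vertex of degree less than $2$ is adjacent to $V(\omega)$.
\end{definition}

Polygons are exposed. In an exposed configuration every finite void has a connected complement, so its boundary is dual to a simple cycle. The rest of the paper relies on the next proposition, which is proved in Section \ref{sec:filling}.

\begin{proposition}\label{prop:filling}
There are absolute constants $c_0,C_0,\delta_0>0$ such that the following holds for $\delta\le\delta_0$ and $b$ large enough, depending on $\delta$. Let $X_0\subset\Z^2$, and let $\Sigma\subset\Lambda_N$ be $*$-connected. Let $\mathcal E$ be a set of exposed configurations in $\Lambda_N$ such that, for every $\omega\in\mathcal E$:
\begin{itemize}
\item $X_0$ is the union of $V(\omega)$ and of some finite voids of perimeter at least $C_0b$;
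\item $\Sigma$ contains all the occupied sites adjacent to $V(\omega)$, and its other sites lie in $V(\omega)$.
\end{itemize}
Then, with an error term which is uniform in $X_0$, $\Sigma$ and $\mathcal E$,
\[
\sum_{\omega\in\mathcal E}\Phi(\omega)\le\exp\Big(pN^2-p|X_0\cap\Lambda_N|-20c_0b|\partial X_0|+c_0b|\Sigma|+o(N^2)\Big).
\]
\end{proposition}

\subsection{The pressure vanishes at \texorpdfstring{$x_*$}{x*}}

We may assume $\delta\le\delta_0$. Suppose that $p>0$. Call a family of polygons in $\Lambda_N$ \emph{negligible} if its total weight is at most $e^{(p-\gamma)N^2}$ for some $\gamma>0$ and all large $N$.

For a polygon we take for $\Sigma$ the set of occupied sites adjacent to $V(\omega)$, so that $|\Sigma|\le|\partial V(\omega)|$. Put $q=3e^{-19c_0b}$. When the bound of Proposition \ref{prop:filling} is summed over $X_0$, the choice of the infinite void costs a factor $O(N^2)$. The voids of perimeter $s$ cost a factor at most $\exp(N^2q^s)$. We distinguish three sizes of voids.

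\emph{Large voids.} Choose $s_0\ge C_0b$ with $\sum_{s\ge s_0}q^s\le p\delta/16$. Let $X_0$ consist of $V(\omega)$ and all the voids of perimeter at least $s_0$. The polygons with $|X_0\cap\Lambda_N|\ge\delta N^2/8$ have weight at most $\exp(pN^2-p\delta N^2/16+o(N^2))$, so they are negligible.

\emph{Intermediate voids.} Fix an integer $s\in[C_0b,s_0)$. Let $X_0$ consist of $V(\omega)$ and all the voids of perimeter $s$. Give an extra factor $e$ to each of these voids. We find that the polygons with at least $\delta s^{-4}N^2/8$ of them have weight at most
\[
\exp\big(pN^2-\delta s^{-4}N^2/8+e\,q^sN^2+o(N^2)\big).
\]
They are negligible if $b$ is large, whatever $s$ is. Outside these finitely many families, the intermediate voids cover at most $\sum_s\delta s^{-2}N^2/8\le\delta N^2/8$ sites.

\emph{Small voids.} The voids of perimeter less than $C_0b$ cover at most $C_0b|\partial\omega|$ sites. Every edge lies inside a box of one of two tilings by boxes of side $\ell$, shifted by $(1,1)$ from each other. Multiplying \eqref{eq:local} over the boxes shows that the polygons with $|\partial\omega|\ge12\varepsilon N^2/b$ are negligible. We take $\varepsilon\le\delta/(96C_0)$. For the other polygons, the small voids then cover at most $\delta N^2/8$ sites.

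Thus the polygons with $|\omega|\le(1-\delta/2)N^2$ are negligible. For $t>0$ it follows that
\[
\Xi_N(x_*e^{-t})\le e^{-t(1-\delta/2)N^2}\Xi_N(x_*)+e^{(p-\gamma)N^2},
\]
so $p(x_*e^{-t})\le p-t(1-\delta/2)$ for small $t$. But all equilibrium measures below $x_*$ have density less than $1-\delta$, so $p(x_*e^{-t})\ge p-t(1-\delta)$. This contradiction proves that $p(x_*)=0$.

Since the pressure is non-negative and non-decreasing, it vanishes on $(0,x_*]$. For $x\ge x_*$ we have $p(x)\ge F_x(P_*)\ge(1-\delta)\log(x/x_*)$. Theorem \ref{th:dense} is proved. Note that $x_*$ is the largest zero of the pressure, so it does not depend on $\delta$.

\section{Proof of Theorem \ref{th:collapse}}\label{sec:collapse}

We take $\delta=\min(\delta_0,1/4)$ and $b$ large. Let $W_m$ and $W_m^\circ$ be the total $\Phi$-weights of the walks and of the polygons (up to translation) with $m$ vertices. Then $Z_m=e^{\beta+fm}W_m$ and $Z_m^\circ=e^{fm}W_m^\circ$.

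\subsection{Upper bounds}

\begin{lemma}\label{lem:drop}
Let $\mathcal E$ be a set of exposed configurations in a square box $Q$, all having the same infinite void $V$. Let $\Sigma\subset Q^{(1)}$ be a $*$-connected set which contains $Q^{(1)}\setminus Q$ and all the sites outside $V$ adjacent to $V$, and whose other sites lie in $V$. Then
\[
\sum_{\omega\in\mathcal E}\Phi(\omega)\le\exp\big(-20c_0b|\partial V|+c_0b|\Sigma|\big).
\]
\end{lemma}

\begin{proof}
Tile a box $\Lambda_N$ with $k^2$ translates of $Q^{(1)}$, and put an element of $\mathcal E$ in each. The result is exposed, its weight is the product of the weights, and its infinite void $X_0$ has perimeter $k^2|\partial V|$. The union of the translates of $\Sigma$ is $*$-connected. Apply Proposition \ref{prop:filling} with $p=0$, take the $k^2$-th root, and let $k\to\infty$.
\end{proof}

\emph{Polygons.} Fix $V$ with $|\partial V|=t$. Let $Q$ be a smallest square box containing the complement of $V$. Its side is at most $t/2$, so we may take $|\Sigma|\le4t$. There are at most $3^t$ choices of $V$ up to translation. Hence
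\begin{equation}\label{eq:uppol}
\sum_{\text{polygons},\ \per(\omega)=t}\Phi(\omega)\le3^te^{-16c_0bt}\le e^{-15c_0bt}.
\end{equation}
Since $\per(\omega)\ge4\sqrt{|\omega|}$, we get $W_m^\circ\le e^{-cb\sqrt m}$. We also get $\Xi_N(x_*)\le N^2$.

\emph{Walks.} Let $\omega$ be a walk with $m$ vertices and outer perimeter $t$. From an endpoint of $\omega$, draw a random infinite path with steps to the right and upwards, chosen by P\'olya's urn. At distance $r$ it visits each of the $r+1$ possible sites with probability $1/(r+1)$. So it visits at most $2\sqrt m+1$ occupied sites on average. We can therefore choose two such \emph{rays}, one from each endpoint, containing at most $6\sqrt m$ occupied sites in total.

Delete these sites, and call $\tilde\omega$ the result. The rays lie in $\tilde V=V(\tilde\omega)$, and every component of $\tilde\omega$ is a path whose ends are adjacent to a ray. So $\tilde\omega$ is exposed or empty. Moreover
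\[
\Phi(\omega)\le e^{24b\sqrt m}\Phi(\tilde\omega),\qquad s:=|\partial\tilde V|\ge t-24\sqrt m.
\]
Let $Q$ be a box of side $\lfloor t/2\rfloor$ containing $\omega$. Let $\Sigma$ consist of $Q^{(1)}\setminus Q$, the parts of the rays inside $Q$, and the sites outside $\tilde V$ adjacent to $\tilde V$. Each component of the complement of $\tilde V$ is adjacent to a ray, so $\Sigma$ is $*$-connected. It contains the origin, and $|\Sigma|\le s+5t$.

Given $s$ and $t$, there are at most $C^{s+t}$ choices for $Q$, for the rays inside $Q$, for the states of their sites in $\omega$, for $\Sigma$ and for $\tilde V$. Together with $\tilde\omega$ these data determine $\omega$. We apply Lemma \ref{lem:drop}, whose bound is trivial for the empty configuration, and obtain
\begin{equation}\label{eq:upwalk}
\sum_{\substack{\text{walks},\ |\omega|=m\\ \per(\omega)=t}}\Phi(\omega)
\le e^{24b\sqrt m}\sum_{s\ge t-24\sqrt m}C^{s+t}e^{-19c_0bs+5c_0bt}
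\le e^{Cb\sqrt m-c_0bt}.
\end{equation}
In particular $W_m\le e^{Cb\sqrt m}$.

\subsection{Lower bounds}

Let $M$ be larger than a suitable absolute constant, and put $x=x_*e^{\lambda b/M}$. By \eqref{eq:closing} and Theorem \ref{th:dense},
\[
\Xi_M(x)\ge\exp(\lambda bM/2-CbM).
\]
The polygons with $|\omega|<M^2/4$ contribute at most $e^{\lambda bM/4}\Xi_M(x_*)\le M^2e^{\lambda bM/4}$. If $\lambda$ is a large absolute constant, the other polygons contribute at least $1$. Hence there is an even $m_1\in[M^2/4,M^2]$ with
\begin{equation}\label{eq:onesize}
W^\circ_{m_1}\ge M^{-4}e^{-\lambda bM}.
\end{equation}

We use the usual concatenation of polygons \cite[Section 3.2]{MS}. Place the vertical edge at the lexicographically smallest vertex of a second polygon just to the right of the vertical edge at the largest vertex of a first one, and flip the plaquette between them. This is injective for given lengths, and it does not increase the total boundary. So $W^\circ_{m+m'}\ge W^\circ_mW^\circ_{m'}$.

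For large even $m$, apply \eqref{eq:onesize} with $M=\lfloor\sqrt{m/2}\rfloor$. Then $m/2\le m-m_1\le0.9m$. We iterate until the length is bounded, and there we use $W_m^\circ\ge49^{-m}e^{-4bm}$. Summing a geometric series gives $W_m^\circ\ge e^{-Cb\sqrt m}$.

Deleting an edge or a vertex from a polygon gives a walk. This map is at most two-to-one and increases $|\partial\omega|$ by at most $4$. So $W_m\ge e^{-Cb\sqrt m}$ for all $m$, and the first assertion is proved. The second follows by summing \eqref{eq:uppol} and \eqref{eq:upwalk} over the values of the perimeter, and dividing by these lower bounds.

\section{Proof of Proposition \ref{prop:filling}}\label{sec:filling}

Set $c_2=c_1\kappa/64$, $c_0=c_2/80$ and $K=2304/h$. We choose in this order:
\begin{itemize}
\item a small absolute constant $\eta>0$, and $C_0=2K/\eta^2$;
\item a large absolute constant $L$, with $w$ given by Lemma \ref{lem:channel};
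\item a small absolute constant $\delta_0$, and any $\delta\le\delta_0$;
\item a small $\varepsilon$, with $\ell$ given by Lemma \ref{lem:local};
\item a large $b$, and a multiple $n$ of $4w$ in $[Kb,2Kb]$.
\end{itemize}
In this section $C$ depends on none of these choices, while $O(\cdot)$ and $o(\cdot)$ may depend on all of them. All the configurations of $\mathcal E$ have the same infinite void, which we denote by $V$.

We shall cut a configuration along curves surrounding $X_0$, and replace what lies on the side of $X_0$ by a sample of $P_*$. It is expensive to cut through other voids, so we begin by absorbing those which are too close.

\subsection{Absorbing the neighbouring voids}

Let $\omega\in\mathcal E$. Put $O_0=X_0$ and define recursively
\[
O_i^+=O_i^{(5n)},\qquad X_{i+1}=\text{the union of the voids meeting }O_i^+,\qquad O_{i+1}=O_i^+\cup X_{i+1}.
\]
Every void meeting $O_i$ is contained in $X_i$. Let $S_i=|\partial X_i|$. Let $k$ be the first index with $S_{k+1}\le(1+\eta)S_k$, and write $X=X_k$ and $S=S_k$. The sequence $(S_i)$ grows geometrically up to $k$. Hence $k=O(\log N)$, $\sum_{i\le k}S_i\le2S/\eta$, and $S_i\ge(1+\eta i)S_0$ for $i\le k$.

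Each $O_i$ has at most $J=1+\eta^2S_0/n$ components. By Lemma \ref{lem:dil}, $|\partial O_i^{(r)}|\le S_i+8(5ni+r)J$. So for $i\le k$ and $r\le10n$,
\begin{equation}\label{eq:growth}
|\partial O_i^{(r)}|\le(1+C\eta)S_i+O(\log N),\qquad |O_i^{(r)}\setminus O_i|\le CnS_i+O(\log N).
\end{equation}
Summing the second bound gives
\begin{equation}\label{eq:volume}
|O_k^{(10n)}\setminus X|\le CnS/\eta+O(\log^2N).
\end{equation}

A vacant site of $O_k^+\setminus O_k$ lies in a finite void of $X_{k+1}\setminus X_k$, within distance $5n$ of the boundary of that void. A void of perimeter $s$ has at most $Cns$ such sites. Therefore
\begin{equation}\label{eq:fewvac}
\#\{\text{vacant sites in }O_k^+\setminus O_k\}\le Cn\eta S.
\end{equation}

Let us count the possible sequences $(X_i)$. Each void of $X_{i+1}\setminus X_i$ has a boundary edge at a site of $O_i^+\setminus O_i$. Give weight $(Cn)^{-s}$ to a void of perimeter $s$, with $C$ large. Then the total weight of the possible families of new voids is at most $\exp(|O_i^+\setminus O_i|/n)$. So the number of choices of $X_{i+1}$, given $X_i$, $O_i$ and $S_{i+1}$, is at most
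\[
(Cn)^{S_{i+1}-S_i}\exp\big(CS_i+O(\log N)\big).
\]
Given $S$, there are at most $2^S$ increasing sequences $(S_i)_{i\le k}$. For $b$ large, the number of sequences $(X_i)_{i\le k}$ with a given value of $S$ is thus at most
\begin{equation}\label{eq:count}
\exp\big(CS\log b+o(N^2)\big).
\end{equation}

\subsection{Choice of the cut}

Tile $\Z^2$ with \emph{cells} of side $n$. For $U=O_k$ or $U=O_k^+$, consider the union of the cells meeting $U^{(n)}$. Let $U'$ be the set of $v$ such that the cell with lower left site $v$ meets $U^{(n)}$. The mean perimeter of our union over the $n^2$ positions of the grid is
\[
\frac1n\sum_{i=1,2}|U'\,\triangle\,(U'+ne_i)|\le|\partial U'|.
\]
Since $U'$ is contained in $O_k^{(7n)}$ and is obtained from $O_k$ by unit dilations, the first bound of \eqref{eq:growth} applies to it. We fix a position of the grid for which the perimeter is at most $|\partial U'|$.

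Now translate the union, together with its grid, by $(j,j)$, where $0\le j<n/4$. Let $\Gamma$ be the boundary of the translate. Its length satisfies
\begin{equation}\label{eq:length}
|\Gamma|\le(1+C\eta)S+O(\log N).
\end{equation}
Let $R$ be the part of the translate formed by the cells within distance $3n$ of $\Lambda_N$. We call $R$ a \emph{cut}. Its boundary consists of $\Gamma$ and of an outer rectangle of length $O(N)$. The curves of $\Gamma$ stay at distance at least $n/2$ from $U$, and $R\setminus X\subset O_k^{(10n)}\setminus X$.

We also tile $\Z^2$ with \emph{squares} of side $w$, in such a way that the corners of the cells are centres of squares. A square is a \emph{corridor} if its centre lies on $\Gamma$ and is not the corner of a cell. Along each cell side in $\Gamma$, the corridors form a band. The long side of this band which is outside $R$ is a segment of length $n-w$, called an \emph{outer segment}.

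Let $\calm$ be the number of pairs of consecutive edges crossing an outer segment which are both present or both absent in $\omega$. Let $\vac$ be the number of edges crossing an outer segment whose endpoint outside the band is vacant. We define
\[
\cost(\omega,R)=|\Gamma|-c_1\calm+\vac.
\]

\begin{lemma}\label{lem:cut}
For $N$ large and every $\omega\in\mathcal E$, there is a cut $R$ satisfying one of the following.
\begin{enumerate}
\item[(A)] $\cost(\omega,R)\le(1-c_2)S+N$.
\item[(B)] $\cost(\omega,R)\le3S+N$, and $\omega$ induces a bad pattern on at least $nS/(256\ell^2)$ boxes of the grid $\ell\Z^2$ which are contained in $R$ and are at distance at least $2$ from $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $U=O_k$, and suppose that (A) fails for all $j$. As $j$ varies, a given site is counted at most $C$ times in $\vac$, and all the sites counted lie in $O_k^+\setminus O_k$. By \eqref{eq:fewvac}, the mean of $\vac$ over $j$ is at most $C\eta S$. Together with \eqref{eq:length}, this shows for $\eta$ small that $|\Gamma|\ge S/2$, and that the mean of $\calm$ is at most $2c_2S/c_1$.

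As $j$ varies, each of the $|\Gamma|/n$ outer segments sweeps a rectangle of $n/4$ by $n/2$ plaquettes, in the middle of its length. The rectangles of parallel segments are disjoint, and each contains at least $n^2/(32\ell^2)$ boxes of the grid $\ell\Z^2$. So there are at least $nS/(64\ell^2)$ pairs formed by a rectangle and a box inside it. A box which is not bad has at least $\kappa\ell^2$ calm plaquettes of each kind. Hence the number of pairs whose box is not bad is at most
\[
\frac n4\cdot\frac{2c_2S}{c_1}\cdot\frac1{\kappa\ell^2}=\frac{nS}{128\ell^2}.
\]
A box occurs in at most two pairs, so there are at least $nS/(256\ell^2)$ bad boxes. They lie in $O_k^+\cap\Lambda_N^{(n)}$, far from $X$.

Now take the cut built from $U=O_k^+$ with $j=0$. It contains these boxes, and its cost is at most $2|\Gamma|\le3S+N$.
\end{proof}

Choose such a cut for each $\omega$. The \emph{data} of $\omega$ are the sequence $(X_i)_{i\le k}$, the cut with its grid, and the letter (A) or (B). The bound \eqref{eq:count} also holds for the number of data. In the next two subsections we fix the data, and we denote by $\mathcal E'$ the corresponding subset of $\mathcal E$.

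\subsection{Sewing a sample of the dense phase}

We regard $R$ as a closed subset of the plane. Its \emph{main component} is the one containing the outer rectangle. Every component of $R$ contains a void of $X_0$ (intersected with $R$ in the case of $V$), and the main component contains all the sites adjacent to $V$ in $\Lambda_N$.

\paragraph{A network.}
Let $\T$ consist of the following cells of $R$: those not contained in $X$, those meeting $\Sigma$, those along the outer rectangle, and a straight row of cells running in $V$ from the outer rectangle to a cell meeting $\Sigma$. Every cell of $R$ touching the boundary of $R$ belongs to $\T$.

In each component of $R$, the union of the closed cells of $\T$ is connected. Indeed, take a path of cells of $R$ between two cells of $\T$. We may assume that it enters and leaves the cells contained in $X$ through sides. A stretch of such cells then lies in a single void. We can go around this void along the $*$-connected set of the occupied sites adjacent to it. If the void is $V$, we use $\Sigma$, the row and the outer cells instead.

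Let us bound $|\T|$. The cells which meet $\Sigma$, or which contain a site adjacent to a finite void of $X$ of perimeter at least $n$, number at most $C(1+(S+|\Sigma|)/n)$. Any other cell of $R$ not contained in $X$ is covered by $R\setminus X$ and by voids of $X$ of perimeter less than $n$. These voids have total area at most $nS$. So by \eqref{eq:volume},
\[
n|\T|\le C(S/\eta+|\Sigma|)+O(N).
\]
Let $\N$ be the set of squares whose centre lies on the boundary of a cell of $\T$. It is connected through sides within each component of $R$. It contains all the squares centred on the boundary of $R$, and
\begin{equation}\label{eq:network}
w^2|\N|\le Cw(S/\eta+|\Sigma|)+O(N).
\end{equation}

\paragraph{The construction.}
Let $\omega\in\mathcal E'$, and let $\omega'$ have law $P_*$. Mark in each square a site next to its centre. A square is \emph{missed} if its marked site is vacant in $\omega'$, which has probability at most $\delta$. The \emph{buffer} $\B$ consists of the squares centred on the boundary of $R$, the missed squares of $\N$, and the squares of $\N$ sharing a side with a missed square of $\N$. The other squares are \emph{core squares} if they lie outside $R$, and \emph{sample squares} if they lie in $R$. Two non-buffer squares with a common corner are of the same kind. The set $A$ of sites in core squares does not depend on $\omega'$.

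We keep the states of $\omega$ in the core squares and those of $\omega'$ in the sample squares. This prescribes entries for the buffer. Each corridor has a core square on one side and a sample square on the opposite side. We split it into $w/L$ channels, whose short sides face these two squares. The other buffer squares are treated with Lemma \ref{lem:square}.

For that lemma we must prescribe an edge at each corner site with exactly one entry. If one of the two sides at this corner is shared with a buffer square, we take the edge running along that side. Otherwise both sides face squares of the same kind, and we take the edge used by the corresponding configuration $\omega$ or $\omega'$. With this rule, every sealed piece is a subpath of $\omega$ or of $\omega'$, and both of its entries come from squares of the corresponding kind.

A \emph{buffer component} is a component of $\B$ for adjacency through sides. Each has an even number of entries. Indeed its boundary is a union of closed curves, each of which runs along squares of one kind. Since $\omega'$ has even degrees, it crosses every closed curve an even number of times. The odd vertices of $\omega$ all lie in the main component of $R$. They are therefore all on the same side of a curve running along core squares, and $\omega$ crosses such a curve an even number of times.

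We can now fill the tiles of all the buffer components and sew them as in Section \ref{sec:surgery}. Let $G$ be the result. It is a finite union of cycles contained in $\Lambda_N^{(5n)}$.

\begin{lemma}\label{lem:polygon}
The configuration $G$ is a polygon.
\end{lemma}

\begin{proof}
The non-sealed pieces of a buffer component lie on one cycle of $G$, which we call the cycle of this component. Every cycle of $G$ is of this form. Otherwise it would be a cycle of $\omega'$, or a cycle of $\omega$ made of core sites and sealed pieces. But $\omega'$ has no cycle, and every component of $\omega$ has a vertex adjacent to $V$, hence deep inside $R$.

Let $R_1$ be a component of $R$. Each component of the complement of $R_1$ in the plane has a connected boundary. The squares centred on this boundary thus belong to one buffer component. Let $\B_0$ be the one for the unbounded complementary component, and let $\B_1$ be another buffer component centred in $R_1$. If all the squares of $\B_1$ were missed, all their neighbours in $\N$ would belong to $\B_1$, and the connectedness of $\N$ would give $\B_1=\B_0$. So $\omega'$ visits the marked site of a square of $\B_1$.

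The component of $\omega'$ through this site is an infinite path, so it eventually reaches $\B_0$. Consider its maximal subpaths in the sample squares of $R_1$ and in the sealed pieces coming from $\omega'$. Each of them is kept in $G$ and joins two non-sealed pieces. Between two such subpaths, the path stays in the buffer or in the complement of $R_1$, so it leaves from the buffer component in which it arrived. Hence $\B_1$ and $\B_0$ have the same cycle. There is thus one cycle for each component of $R$.

Finally, let $R_1$ not be the main component. It contains a finite void of $X_0$, hence a vertex of $\omega$ far from its boundary. Since $\omega$ is exposed, a path of $\omega$ leads from this vertex to a vertex adjacent to $V$. Its maximal subpaths in the core squares and in the sealed pieces coming from $\omega$ are kept in $G$, and they join non-sealed pieces. Between two of them the path stays in squares centred in a single component of $R$. So $R_1$ has the same cycle as the main component.
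\end{proof}

\begin{lemma}\label{lem:seam}
Let $D$ be the number of edges of $\partial G$ with an endpoint in the buffer. For every $\omega\in\mathcal E'$,
\[
\E D\le\cost(\omega,R)+\Big(\frac CL+\delta+\frac{3w^2}n\Big)|\Gamma|+15\delta w^2|\N|+O(N).
\]
\end{lemma}

\begin{proof}
A square meets at most $3w^2$ edges. The mean number of buffer squares which are not corridors is at most $|\Gamma|/n+5\delta|\N|+O(N)$. Any other edge counted in $D$ has a vacant endpoint in a channel, or a vacant endpoint in a core or sample square next to a corridor. The edges of the second type number at most $\vac+\delta|\Gamma|$ on average.

Consider one channel. Let $u_y=a_y-a_{y+1}$ on its core side and $u_y'=a'_y-a'_{y+1}$ on its sample side. By Lemma \ref{lem:channel}, its vacant sites meet at most $\sum_y|u_y-u'_y|+C$ edges. By stationarity, $\E u'_y=0$. If $u_y=\pm1$, then $|u_y-u_y'|=1-u_yu_y'$ has mean exactly $1$. If $u_y=0$, the mean is $P_*(u'_y\neq0)\le1-c_1$, by \eqref{eq:calm}. There are at most $|\Gamma|/L$ channels, and each pair counted in $\calm$ lies in one of them or between two consecutive ones. Summing gives the result.
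\end{proof}

\subsection{Discrimination by specific entropy}

Let $\mathcal A$ be the set of restrictions to $A$ of the elements of $\mathcal E'$. Choose one representative $\omega\in\mathcal E'$ for each $\xi\in\mathcal A$. Let $\xi$ be random with law proportional to $\Phi$, let $\omega'$ be independent of $\xi$, and build $G$ from the representative of $\xi$ and from $\omega'$. Put $\theta=1-c_2$ in case (A) and $\theta=3$ in case (B).

Let $B$ be the set of sites of $R$ outside the squares of $\N$. This set is deterministic, and $|R\setminus B|\le w^2|\N|$. The polygon $G$ determines both $\xi$ and $\omega'_B$. Therefore
\[
H(G)\ge H(\xi)+|B|\,s(P_*).
\]
An edge of $\partial G$ lies inside $A$, or is an edge of $\partial\omega'$ inside $R$, or is counted in $D$. Since $1/49\le x_*\le1$,
\[
\E\log\Phi(G)\ge\E\log\Phi(\xi)+|B|\rho(P_*)\log x_*-|R|\,b\,e(P_*)-Cw^2|\N|-b\,\E D.
\]
We add these two inequalities and use $F_{x_*}(P_*)=p$ and $s(P_*)\le\log7$. By Lemma \ref{lem:polygon} and Gibbs' inequality,
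\[
\log\Xi_{N+10n}(x_*)\ge\log\sum_{\xi\in\mathcal A}\Phi(\xi)+p|R|-Cw^2|\N|-b\,\E D.
\]
The left side is $pN^2+o(N^2)$ by Proposition \ref{prop:pressure}. We insert Lemmas \ref{lem:cut} and \ref{lem:seam}, together with \eqref{eq:length} and \eqref{eq:network}. Taking $L$ large, then $\delta_0$ small, then $b$ large, we obtain
\begin{equation}\label{eq:core}
\log\sum_{\xi\in\mathcal A}\Phi(\xi)\le pN^2-p|R|+\Big(\theta+\frac{c_2}4\Big)bS+c_0b|\Sigma|+o(N^2).
\end{equation}

It remains to sum over the part of $\omega$ which was thrown away. The sites of $X$ are vacant, and the edges of $\partial X$ give a factor $e^{-bS}$. Consider the boxes of the grid $\ell\Z^2$ which are contained in $R$, disjoint from $A$, and at distance at least $2$ from $X$. Since $\omega$ is exposed, it induces a pattern on each of them. There are at most $|R\setminus X|/\ell^2$ such boxes. The bad boxes found in case (B) are among them, because they lie in $O_k^+\cap\Lambda_N^{(n)}$ and so are far from the boundary of $R$.

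The sites outside $A$, $X$ and these boxes are within distance $w+\ell$ of the boundary of $R$ or within distance $\ell+1$ of $\partial X$. There are at most $C(w+\ell^2)S+O(N)$ of them. Each has at most $17$ states, and we bound their weights by $1$. Multiplying \eqref{eq:local} over the boxes gives
\begin{equation}\label{eq:removed}
\sum_{\omega\in\mathcal E'}\Phi(\omega)\le
\exp\Big(-bS+(p+\varepsilon)|R\setminus X|+C(w+\ell^2)S+O(N)\Big)\sum_{\xi\in\mathcal A}\Phi(\xi).
\end{equation}
In case (B) the bad boxes give an additional factor
\[
\exp\Big(-\frac h3\cdot\frac{nS}{256}\Big)\le e^{-3bS},
\]
by the choice of $K$.

We now combine \eqref{eq:core} and \eqref{eq:removed}. The bulk terms give
\[
-p|R|+p|R\setminus X|\le-p|X_0\cap\Lambda_N|.
\]
The main surface terms give $-c_2bS$ in case (A), and $-bS\le-c_2bS$ in case (B). By \eqref{eq:volume}, we have $\varepsilon|R\setminus X|\le c_2bS/4+o(N^2)$ for $\varepsilon$ small. For $b$ large, the term $C(w+\ell^2)S$ and the logarithm of \eqref{eq:count} add up to at most $c_2bS/4+o(N^2)$. So the configurations of $\mathcal E$ with a given value of $S$ have total weight at most
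\[
\exp\Big(pN^2-p|X_0\cap\Lambda_N|-\frac{c_2}4bS+c_0b|\Sigma|+o(N^2)\Big).
\]
Since $|\partial X_0|\le S\le4N^2$ and $c_2/4=20c_0$, Proposition \ref{prop:filling} follows.

\section{Proof of the lemmas}\label{sec:lemmas}

\subsection{Proof of Lemma \ref{lem:square}}

Write $Q=\{1,\dots,w\}^2$. The non-corner boundary sites form four segments of $w-2$ sites, which we orient clockwise. After adding the prescribed edges, call a site of a segment a \emph{terminal} if it has degree one. The number of terminals is even. A site of a segment can have degree two only if it is an end of the segment and belongs to a sealed piece.

On a segment with an odd number of terminals, call the first one \emph{special}. If it is not the first or second site of the segment, extend it backwards along the segment to the second site. Join the other terminals of each segment in consecutive pairs, by \emph{arcs} running along the segment.

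Next add the \emph{ring}, that is the boundary cycle of $\{2,\dots,w-1\}^2$. Each segment faces one side of the ring, site by site. For a special terminal $t$, let $v$ be the site of the ring facing $t$, and $v^+$ the next site clockwise. Add the edge $tv$, delete the edge $vv^+$, and join $v^+$ to its neighbour in $\{3,\dots,w-2\}^2$.

This creates zero, two or four terminals on the boundary cycle of $\{3,\dots,w-2\}^2$, near distinct corners. Join them in consecutive pairs along the sides of that cycle. All degrees are now $0$ or $2$.

With zero or two special terminals, the sites of the ring belong to a single piece. With four, they belong to two pieces, which contain paths along opposite sides of the inner cycle. We replace a middle edge of one path by a straight detour of width two which ends next to the other path. This creates a switch between the two pieces.

Finally, each arc has an edge facing an edge of the ring. That edge of the ring was not deleted, since a special terminal lies on no arc. The two edges form a switch. All these switches are edge-disjoint, and they link the non-sealed pieces.

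\subsection{Proof of Lemma \ref{lem:channel}}

For $0\le i\le w$, \emph{interface} $i$ is the line between columns $i$ and $i+1$. At an interface, a row is a \emph{strand} if its horizontal edge is present, and a \emph{hole} otherwise. The \emph{charge} is the sum of $(-1)^{i+y}$ over the holes $y$. We build the left half of the filling column by column, by splitting the rows into the following elements.
\begin{itemize}
\item A strand continues straight.
\item A hole and a neighbouring strand are joined by a vertical edge and exchange their rows. We say that the hole \emph{moves}.
\item Two neighbouring holes are joined by a vertical edge, and both become strands. We say that they are \emph{capped}.
\item A hole stays in its row, and its site is vacant.
\end{itemize}
The first three elements preserve the charge, and the last changes it by $2$. The right half is built from the right by the mirror rules.

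A \emph{pile} is a possibly empty set of holes $\{y,y+2,\dots,y+2(k-1)\}$. Its charge is $\pm k$. It is \emph{settled} if $k\le L/2-4$ and, when $k\ge1$, $y\in\{3,4\}$. A settled pile can wait for any number of columns without vacant sites, by moving up and down. We use four operations, each of which takes a number of columns bounded in terms of $L$.

\paragraph{Compressing.}
An \emph{upward column} on an interval of rows acts as follows. In each maximal run of holes, it caps pairs from the bottom and moves up the hole that may be left over. If that hole is in the top row of the interval, it stays. Downward columns are symmetric.

We start with an upward column on all the rows. This uses at most one vacant site. Afterwards the \emph{spread}, that is the distance between the extreme holes, is at most $L-2$. We then repeat the following steps.

If two consecutive strands $y,y+1$ lie between holes, we apply an upward column to the rows up to $y$ and a downward column to the others. This decreases the spread and does not increase the number of holes. Otherwise, if two holes are neighbours, we apply an upward column if row $L$ is a strand, and a downward column if it is not. In the latter case row $1$ is a strand. This decreases the number of holes and does not increase the spread. These steps use no vacant site, and they end with a pile.

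\paragraph{Shortening.}
In a pile with $k\ge2$, let the top hole stay while the others move up. In the next column, cap the two top holes and move the others back down. This removes the two top holes and uses one vacant site. If $k=1$, letting the hole stay for one column reverses the charge.

\paragraph{Settling.}
Any pile has $k\le L/2$. So we can settle it by shortening it at most twice and then translating it.

\paragraph{Stirring.}
Start from a settled pile with $k$ holes. For $i=0,\dots,k$ in turn, move the $i$ lowest holes down and the others up, and then move them back. No strand is created or lost, so we can number the strands from the bottom. Any two consecutive strands occupy neighbouring rows at some interface of this routine. Indeed, if the $i$-th hole lies between them in the pile, then no hole does after the $i$ lowest holes have moved down and the others up. At such an interface the two strands form a switch. We repeat the routine $3L$ times, and use non-consecutive repetitions for different pairs, so that the switches are edge-disjoint. This links all the strands present.

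\paragraph{The filling.}
From the left we compress, settle, wait and stir, so as to arrive at column $i_0$. In columns $i_0$ and $i_0+1$ the pile waits, while rows $1$ and $L$ take care of the entries at the bottom and at the top. If there is no entry, the strand of that row continues. If there is one, the strand leaves through it in the first column, and the new hole stays in the second. If there are two, the strand leaves through the first and a new strand comes in through the second. We then compress and settle again. From the right we just compress and settle.

So far we have used at most $C$ vacant sites. We take $w$ even. The charges $q_1,q_2$ of the two piles then differ by at most $C$ from $q=\sum(-1)^ya_y$ and $q'=\sum(-1)^ya'_y$. Since the number of entries is even, $q_1$ and $q_2$ have the same parity. By shortening, and if necessary reversing a single hole, we make the two charges equal with $|q_1-q_2|/2$ further vacant sites. We let both piles wait, and we stir the left one once more just before the middle interface.

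Two settled piles with the same charge at the same interface coincide. So the two halves fit together. The lengths of all the operations are bounded in terms of $L$, so waiting allows us to choose $i_0$ and $w$ depending only on $L$.

Going towards the middle, a strand can end only at an entry in column $i_0$. So every piece contains a strand of one of the two stirrings. At least $L/2$ strands take part in the first stirring and at most two leave afterwards, so some strand takes part in both. All the pieces are therefore linked.

Finally, with $d_y=a_y-a'_y$,
\[
2|q-q'|=\Big|2\sum_{y=1}^L(-1)^yd_y\Big|\le\sum_{y=1}^{L-1}|d_y-d_{y+1}|+2.
\]
The number of vacant sites is at most $|q-q'|/2+C$, which gives the announced bound.

\end{document}
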